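\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\thk}{{\rm th}}

\begin{document}

\title{Thick embeddings below the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The thickness of an $n$-dimensional simplicial complex embedded in the unit ball of $\R^d$ is the least distance between two disjoint simplices. Kolmogorov--Barzdin and Gromov--Guth established polynomial bounds on thickness in the stable range $d\geq 2n+1$. We prove a polynomial bound in the entire metastable range $2d\geq 3n+3$: any complex with $N$ simplices which embeds in $\R^d$ has an embedding of thickness at least $N^{-C}$. For $2d\geq 3n+4$ the same bound holds in every isotopy class. In contrast, below the stable range the number of simplices in a PL embedding may have to be exponential. We also prove a conjecture of Freedman and Krushkal: in codimensions $0,1$ and for $d\geq5$, thickness has no recursive lower bound.
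\end{abstract}

\maketitle

\section{Introduction.}

All complexes in this paper are finite, and an $n$-complex is a simplicial complex of dimension at most $n$. In the stable range $d\geq 2n+1$ every $n$-complex embeds in $\R^d$, and it does so with polynomial thickness \cite{KB, GG}. Freedman and Krushkal \cite{FK} showed that for $d=2n$ two measures of complexity become at least exponential. One is the number of simplices in a PL embedding, and the other is a version of thickness which also bounds the curvature of the simplices. They left open whether the other measures, among them the original thickness of Gromov and Guth, undergo the same transition. We show that this thickness does not. It remains polynomial throughout the metastable range.

\begin{definition}
The {\em thickness} of an embedding of a complex $K$ in the unit ball $B^d\subset\R^d$ is the least distance between the images of two disjoint simplices of $K$. Its supremum over all topological embeddings is denoted $\thk_d(K)$.
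\end{definition}

A PL embedding is linear on some subdivision of $K$, but its thickness always refers to the original simplices.

\begin{theorem}\label{main} \sl
Let $n\geq 2$ and $2d\geq 3n+3$. There is a constant $C=C(n,d)$ such that the following holds for every $n$-complex $K$ with $N\geq2$ simplices.

{\rm (a)} If $K$ topologically embeds in $\R^d$, then it has a PL embedding in $B^d$ of thickness at least $N^{-C}$.

{\rm (b)} If $2d\geq 3n+4$, then every PL embedding $K\hookrightarrow\R^d$ is ambient isotopic to a PL embedding in $B^d$ of thickness at least $N^{-C}$.
\end{theorem}

{\bf Remarks.} 1. No bound on the local combinatorial complexity of $K$ is assumed. A power of $N$ is unavoidable, since the vertices have to be separated from each other.

2. For $n\geq3$ part (a) applies to the complexes of \cite[Theorem 1.4]{FK}, every embedding of which in $\R^{2n}$ contains two spheres with an exponentially large linking number.

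3. A fixed complex may have infinitely many isotopy classes, with unbounded linking numbers. The bound in (b) is the same for all of them.

\smallskip

In the smallest codimensions the behavior is quite different.

\begin{theorem}\label{nonrec} \sl
Let $d\geq 5$ and $n\in\{d-1,d\}$. There are $n$-complexes $K_i$ with $N_i\to\infty$ simplices, admitting both PL and cell-wise smooth embeddings in $\R^d$, such that for every recursive function $r\colon{\mathbb N}\to{\mathbb Q}_{>0}$,
$$\thk_d(K_i)<r(N_i)\quad\text{for all sufficiently large } i.$$
\end{theorem}

The thickness used in \cite{FK} is at most $\thk_d$, so this proves \cite[Conjecture 2.2]{FK}. The proof is given in section \ref{sec:nonrec}.

To describe the proof of theorem \ref{main}, let $P(K)\subset K\times K$ be the union of the products of disjoint simplices, with the involution exchanging the factors. For $g\colon K\to\R^d$ write
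$$\tilde g(x,y)=g(x)-g(y).$$
If $\tilde g\neq0$ on $P(K)$, then $g$ is an {\em almost embedding}, and its {\em Gauss map} $\tilde g/|\tilde g|\colon P(K)\to S^{d-1}$ is equivariant for the antipodal involution. We will prove the following statement.

\begin{theorem}\label{realize} \sl
Under the hypotheses of theorem \ref{main}, every equivariant map $\Phi\colon P(K)\to S^{d-1}$ is equivariantly homotopic to the Gauss map of a PL embedding $K\hookrightarrow B^d$ of thickness at least $N^{-C}$.
\end{theorem}

Part (a) of theorem \ref{main} is an immediate consequence. Part (b) follows from Weber's theorem \cite{Weber} that for $2d\geq3n+4$, PL embeddings with equivariantly homotopic Gauss maps are ambient isotopic.

The idea is that a simplex may run many times through the same region without losing thickness. In section \ref{sec:model} we map $K$ to a complex $X$ of polynomial size, and all large linking numbers are absorbed into the multiplicities of this map. Section \ref{sec:almost} places $X$ in $\R^d$, which gives a well separated system of open sets, one for each simplex of $K$. Section \ref{sec:embed} finds an embedding of $K$ which follows these sets. A table and several questions conclude the paper.

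Next we review the earlier work on which the proofs rely. For complexes of bounded local complexity in the stable range, the optimal thickness is $N^{-1/(d-n)}$ up to an $\epsilon$ in the exponent \cite{GG}, extending the case of graphs in $\R^3$ \cite{KB}. Without the estimate, theorem \ref{realize} is due to Weber \cite{Weber}. Mapping telescopes are used in \cite{FK} to force large linking numbers; here they serve to compress them. They are inserted by a block replacement of the kind familiar from hyperbolization \cite{DJ}. Lemma \ref{bounded} is an equivariant form of an argument of Chambers, Dotterrer, Manin and Weinberger \cite{CDMW}. Proposition \ref{removal} is a quantitative version of Weber's theorem on almost embeddings (cf. \cite{KS}). Its proof adapts the Gromov--Eliashberg method of changing one coordinate at a time, which Sz\H{u}cs \cite{Szucs} applied to smooth embeddings. The complexes in theorem \ref{nonrec} are those considered in \cite{MTW, FK}.

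\section{Non-recursive thickness in codimensions $0,1$.}\label{sec:nonrec}

By Novikov's theorem \cite{VKF}, for $d\geq5$ there is a computable sequence of triangulated homology $d$-spheres for which simple connectivity is undecidable. The construction can be carried out smoothly \cite[Appendix]{Nab}, and we take the triangulations to be smooth. The plan is to extract a certificate of simple connectivity, of bounded size, from a thick embedding.

\smallskip

{\em Proof of theorem \ref{nonrec}.} Let $\Sigma_0$ be a member of the sequence. Let $\Sigma$ be an iterated barycentric subdivision of it, so fine that for each simplex $c$ of $\Sigma$, all simplices meeting $c$ lie in the open star of some vertex $v(c)$ of $\Sigma_0$. Let $K$ be the $(d-1)$-skeleton of $\Sigma$, and let $K^+\supset K$ be $\Sigma$ with one open $d$-simplex removed. If $\pi_1\Sigma=1$, then $\Sigma$ minus a point is diffeomorphic to $\R^d$. In this case $K$ and $K^+$ have both cell-wise smooth and PL embeddings in $\R^d$.

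Let $\mathcal G$ be a triangulation of $[-1,1]^d$. A {\em certificate on} $\mathcal G$ consists of a simplicial map $G\colon\mathcal G\to\Sigma_0$ and a map $h$ from the $1$-skeleton of $\Sigma$ to $\mathcal G$, taking vertices to vertices and edges to simple (possibly constant) edge paths. We require that for each vertex or edge $a$ of $\Sigma$, the set $Gh(a)$ lie in the smallest simplex of $\Sigma_0$ containing $a$. Then the inclusion of the $1$-skeleton into $\Sigma$ is homotopic to $Gh$, which factors through a cube. So a certificate implies $\pi_1\Sigma=1$. For a given $\mathcal G$ its existence is decided by a finite search.

Suppose $e\colon K\to B^d$ is an embedding of thickness $T$. We claim that there is a certificate on any $\mathcal G$ of mesh less than $T$. For each $d$-simplex $s$ of $\Sigma$, the set $K\smallsetminus\partial s$ is connected. By the Jordan--Brouwer theorem, one of the two components of $S^d\smallsetminus e(\partial s)$ is therefore a component $V_s$ of $S^d\smallsetminus e(K)$, with frontier $e(\partial s)$. By Alexander duality the number of components of $S^d\smallsetminus e(K)$ equals the number of $d$-simplices, so all of them arise in this way.

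For $p\in V_s$ set $c(p)=s$, and for $p=e(x)$ let $c(p)$ be the smallest simplex containing $x$. Then
\begin{equation}\label{meet}
|p-p'|<T\ \Longrightarrow\ c(p)\cap c(p')\neq\emptyset .
\end{equation}
Indeed, if $c(p)$ and $c(p')$ are disjoint, then the segment $pp'$ meets both $e(K\cap c(p))$ and $e(K\cap c(p'))$, and these sets are at least $T$ apart.

Define $G(p)=v(c(p))$ on the vertices of $\mathcal G$. If $p_0,\dots,p_l$ span a simplex, then by (\ref{meet}) the open stars of all the $G(p_i)$ contain $c(p_0)$. Hence $G$ is simplicial. For a vertex $a$ of $\Sigma$, let $h(a)$ be a vertex of a simplex of $\mathcal G$ containing $e(a)$. For an edge $a$, let $h(a)$ be a simple edge path in the union of the simplices meeting $e(a)$. In both cases, if $p$ is a vertex of $h(a)$ then $c(p)$ meets $a$ by (\ref{meet}). So $a$ lies in the open star of $G(p)$, and the claim follows.

If the thickness of the embeddable complexes $K$, or of the embeddable complexes $K^+$, had a positive recursive lower bound, we could search a sufficiently fine grid for a certificate and so decide whether $\pi_1\Sigma=1$. Thus every positive recursive bound is violated. It is violated infinitely often, since finitely many of its values can be lowered. Finally, list the positive recursive functions as $r_1,r_2,\dots$, and choose $K_i$ with $N_i\geq i$ violating $\min(r_1,\dots,r_i)$. \qed

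\section{Compressing the linking numbers.}\label{sec:model}

The rest of the paper proves theorem \ref{realize}. If $d\geq2n+2$, all equivariant maps are homotopic, and it suffices to place the vertices at consecutive integer points of the moment curve and rescale (see the end of lemma \ref{straight}). So assume $d\leq2n+1$, and set
$$m=d-1,\qquad k=2n-d+1\geq0 .$$
The hypotheses give
\begin{equation}\label{ineq}
3n<2m,\qquad k+n<m,\qquad k+1<n\leq m-2 .
\end{equation}
The word {\em bounded} means bounded in terms of $n,d$, and {\em polynomial} means at most $N^C$ for some $C=C(n,d)$.

A {\em model} of $K$ is an $n$-complex $X$, covered by subcomplexes $X_\sigma$ indexed by the simplices of $K$, together with a map $\iota\colon K\to X$, such that
$$\iota(\sigma)\subset X_\sigma,\qquad X_\sigma\cap X_\tau=X_{\sigma\cap\tau},\qquad X_\emptyset=\emptyset .$$
For a model, $P(X)$ denotes the union of the products $X_\sigma\times X_\tau$ with $\sigma\cap\tau=\emptyset$. The {\em size} of a PL map is the least number of simplices in a triangulation on which it is linear. No bound is imposed on $\iota$.

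\begin{proposition}\label{model} \sl
For every equivariant map $\Phi\colon P(K)\to S^m$ there are a model $X$ with polynomially many simplices and an equivariant PL map $\Psi\colon P(X)\to\R^d\smallsetminus 0$ of polynomial size, such that $\Psi\circ(\iota\times\iota)$ is equivariantly homotopic to $\Phi$.
\end{proposition}

We start with two lemmas about equivariant maps. Let $Q$ be a cell complex of dimension at most $2n$ with an involution $t$ which acts freely on the cells. For an equivariant map $\Phi\colon Q\to S^m$ let $u(\Phi)\in H^m(Q;\R)$ be the pullback of the generator. Set $Sy=y+(-1)^dt^*y$, so that $Su(\Phi)=2u(\Phi)$. By (\ref{ineq}), the groups $\pi_i(S^m)$ with $m<i\leq2n$ are stable and finite.

\begin{lemma}\label{add} \sl
There are an integer $b=b(n,d)>0$ and an operation $\Phi\oplus y$, defined for equivariant homotopy classes $\Phi$ and for $y\in H^m(Q;\Z)$, which is natural with respect to equivariant maps and satisfies
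$$\Phi\oplus0=\Phi,\qquad u(\Phi\oplus y)=u(\Phi)+b\,Sy .$$
\end{lemma}

{\em Proof.} The $(2n+1)$-skeleton of $K(\Z,m)$ has a map to $S^m$ of some degree $b>0$ on the bottom cell, because each obstruction is killed by composing with a self-map of $S^m$ of suitable degree \cite{Serre}. Hence $y$ naturally determines a homotopy class $g\colon Q\to S^m$ which pulls the generator back to $by$.

The map $(\Phi,g,g\circ t)\colon Q\to(S^m)^3$ is equivariant for the involution $(p_1,p_2,p_3)\mapsto(-p_1,p_3,p_2)$. Fix $o\in S^m$, and consider the invariant subspace
$$W=(S^m\times o\times o)\,\cup\,(o\times S^m\times o)\,\cup\,((-o)\times o\times S^m).$$
Its inclusion is $(2m-1)$-connected, and the action on $Q$ is free. So our map deforms equivariantly into $W$, uniquely up to homotopy. Define $\Phi\oplus y$ by composing with the equivariant map $W\to S^m$ which equals $p_1$, $p_2$ and $-p_3$ on the three spheres. \qed

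\smallskip

The {\em height} of a real cohomology class is the least sup norm of a cellular cocycle representing it. We will use regular cell complexes in which each cell has a bounded number of faces. Passing to a subdivision multiplies heights by at most a bounded factor, since the acyclic carrier construction gives a chain map of bounded norm from the subdivision to the original complex.

\begin{lemma}\label{bounded} \sl
Suppose $Q$ is simplicial and $u(\Phi)$ has bounded height. Then $\Phi$ is equivariantly homotopic to a map into $\partial[-1,1]^d\cong S^m$ which is PL of bounded size on each simplex.
\end{lemma}

{\em Proof.} After a barycentric subdivision each simplex has a canonical identification with a standard one. We deform $\Phi$ skeleton by skeleton, treating one simplex in each orbit, so that its restrictions to the $i$-simplices belong to a finite list depending only on $n,d$ and the bound on the height.

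Given the list for $i-1$, there are finitely many possible maps on the boundary of an $i$-simplex. If $i\neq m$, each of them has finitely many extensions up to homotopy rel boundary, and we add to the list a PL representative of each.

For $i=m$ the extensions over a simplex $s$ are classified by $u(s)=\int_s\Phi^*{\rm vol}$, where the total volume is $1$, and these values form a coset of $\Z$. It suffices to make the cocycle $u$ bounded. By hypothesis $u=u'+\delta\beta$ with $u'$ bounded and $\beta$ real. Averaging, we may assume that $t^*$ acts on $u'$ and $\beta$ by $(-1)^d$. Round $\beta$ to an integer cochain $\beta'$ with the same symmetry. There is an equivariant homotopy of $\Phi$ which sweeps each $(m-1)$-simplex over the sphere with the degree prescribed by $\beta'$. It returns to the same map on the $(m-1)$-skeleton and replaces $u$ by $u-\delta\beta'$. The norm of this cocycle is at most $\|u'\|+m+1$. \qed

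\smallskip

The model will be built by applying the following construction twice. Let $L$ be an $n$-complex, and let $\Delta$ be the simplex of dimension $l\in\{1,2\}$. Color each vertex of the barycentric subdivision $L'$ by the dimension, modulo $l+1$, of the corresponding simplex of $L$. Let $A\subset L'$ consist of the simplices which miss some color. Then
\begin{equation}\label{dimA}
\dim A\leq n/2\ \text{ if } l=1,\qquad \dim A\leq(2n+1)/3\ \text{ if } l=2 .
\end{equation}
Every other simplex is a join $s_0*\dots*s_l$ of monochromatic faces. The products $s_0\times\dots\times s_l$ are the cells of a complex $Z$ of dimension at most $n-l$. The map $q\colon Z\times\Delta\to L'$, $q(x,\lambda)=\sum\lambda_ix_i$, presents $L'$ as $A\cup_q(Z\times\Delta)$, glued along $Z\times\partial\Delta$.

Let $T$ consist of a collar $\partial\Delta\times[0,1]$ and an $l$-complex attached along $\partial\Delta\times1$. Identify $\partial\Delta\times 0$ with $\partial\Delta$, and define
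$$L[T]=A\cup_q(Z\times T).$$
This is a regular cell complex of dimension at most $n$. (The cells over the collar are the convex polytopes cut out of $L'$ by a collar of $\partial\Delta$ in $\Delta$.) We triangulate it barycentrically when needed. Cellular maps $\Delta\to T$ and $T\to\Delta$ which are the identity on $\partial\Delta$ induce maps
$$\iota\colon L\to L[T],\qquad r\colon L[T]\to L' .$$
The construction is natural for subcomplexes. In particular $r\iota$ preserves each simplex of $L$, so it is homotopic to the identity through such maps. If $L$ is a model of $K$, then so is $L[T]$, with the subcomplexes $L_\sigma[T]$.

\smallskip

{\em Proof of proposition \ref{model}.} The first step makes the height at most exponential, whatever $\Phi$ is. The second step makes it bounded.

{\em Step 1.} Give $P(K)$ the cell structure formed by products of simplices of $K'$. It has $O(N^2)$ cells. By Cramer's rule and Hadamard's inequality, its real $m$-cocycles have a basis $z_1,\dots,z_s$ consisting of integer cocycles of norm $2^{O(N^2)}$. Write $u(\Phi)=\sum c_i\,S[z_i]$ with real $c_i$, and put $a_i=\lfloor c_i/b\rfloor$.

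Take $l=1$, and let $T$ be an interval with $s$ circles attached at its midpoint. Let $\Delta\to T$ be a path which winds $a_i$ times around the $i$-th circle, let $T\to\Delta$ collapse the circles, and set $X_1=K[T]$. Let $\theta_i$ be the cochain on $T$ equal to $1$ on one edge of the $i$-th circle and to $0$ elsewhere. It defines a chain map
$$\lambda_i\colon C_*(X_1)\to C_*(K',A),\qquad \lambda_i(z\times\tau)=\theta_i(\tau)\,q_\#(z\times\Delta),$$
which is zero on $A$ and on $z\times\tau$ for vertices $\tau$. The composition $\lambda_i\iota_\#$ is $a_i$ times the quotient map.

By (\ref{ineq}) and (\ref{dimA}), $\dim A+n<m$. So $z_i$ vanishes on $P(K)\cap(A\times K)$, and
$$y_i=(\lambda_i\otimes r_\#)^*z_i$$
is a well-defined integer cocycle on $P(X_1)$. Its norm is $2^{O(N^2)}$, and $(\iota\times\iota)^*y_i=a_iz_i$. Therefore the class $y=\sum_i[y_i-a_i(r\times r)^*z_i]$ pulls back to zero on $P(K)$. Set
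$$\Phi_1=(\Phi\circ(r\times r))\oplus y .$$
By lemma \ref{add}, $\Phi_1\circ(\iota\times\iota)\simeq\Phi$ and
$$u(\Phi_1)=\sum_i(c_i-ba_i)\,(r\times r)^*S[z_i]\,+\,b\sum_iS[y_i].$$
Since $0\leq c_i-ba_i<b$, this class has height $2^{O(N^2)}$. Triangulate $X_1$, and represent $u(\Phi_1)$ by a cocycle $w$ on products of simplices of $X_1'$, of norm at most $2^h$ with $h=O(N^2)$.

{\em Step 2.} Take $L=X_1$ and $l=2$. Let $T$ consist of the collar, ending in a circle $C_0$, the mapping telescope
$$C_0\overset{\times2}\longrightarrow C_1\overset{\times2}\longrightarrow\cdots\overset{\times2}\longrightarrow C_h,$$
and a triangle (the {\em cap}) filling $C_h$. Each $C_i$ has three edges, and all stages of the telescope are copies of one complex. Since $T$ is contractible, the identity of $\partial\Delta$ extends to a map $\Delta\to T$. Set $X=X_1[T]$ and $\Phi_2=\Phi_1\circ(r\times r)$. Then $X$ is a model of $K$ with polynomially many cells, and $\Phi_2$ pulls back to $\Phi$ up to equivariant homotopy.

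We claim that $u(\Phi_2)$ has bounded height. The telescope carries a bounded real $1$-cocycle $\theta$ which equals $2^{-i}$ on one edge of $C_i$ and $0$ on the other two. To get it, choose such a cocycle on the first stage and halve it at each later one. Define a real chain map $\psi\colon C_*(T)\to C_*(\Delta)$ as follows. It sends all vertices of the telescope to one vertex, each edge $a$ of the telescope to $\theta(a)\,\partial\Delta$, the $2$-cells of the telescope to $0$, and the cap to $2^{-h}\Delta$. On the collar it is induced by a cellular homotopy in $\partial\Delta$, from the identity to a map which collapses two edges and wraps the third once around.

Together with the identity on $A$, the formula $\phi(z\times\tau)=q_\#(z\otimes\psi(\tau))$ defines a chain map $\phi\colon C_*(X)\to C_*(X_1')$ of bounded norm. It takes values in $C_*(A)$, except on the cells $z\times{\rm cap}$. Consequently
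\begin{equation}\label{tiny}
\|\phi(c)\|_1\leq2^{-h}\quad\text{for every cell $c$ with }\dim c>\dim A .
\end{equation}
Both $\phi$ and $r_\#$ preserve augmentation, and for every simplex $\alpha$ of $X_1$ they take the chains of $\alpha[T]$ to the chains of $\alpha$. By the acyclic carrier theorem, $(\phi\otimes\phi)^*w$ represents $u(\Phi_2)$. Now
$$2\dim A\leq(4n+2)/3<(3n+1)/2\leq m,$$
so in every $m$-cell $c\times c'$ of $P(X)$ at least one factor satisfies (\ref{tiny}). Hence $(\phi\otimes\phi)^*w$ is bounded, proving the claim.

Triangulate $X$, subdivide the product cells of $P(X)$ barycentrically, and apply lemma \ref{bounded} to $\Phi_2$. \qed

\section{Thick almost embeddings.}\label{sec:almost}

We use two standard facts. First, in a Euclidean space of bounded dimension, polynomially many simplices can be made subcomplexes of one triangulation of polynomial size: cut along hyperplanes defining them and subdivide barycentrically. So a bounded number of products, common refinements, images and zero sets preserves polynomial size. Second, consider a semialgebraic family of conditions with a $p$-dimensional set of parameters, each of codimension $c$ in a finite-dimensional space of perturbations. For a generic perturbation, the parameters at which the condition holds form a set of dimension at most $p-c$, empty if $p<c$.

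A {\em generic PL map} is one which is linear on the simplices of some triangulation, with generic images of the vertices. The projection $(x,y)\mapsto x$ is denoted $\pi$.

\begin{proposition}\label{removal} \sl
Let $X$ and $\Psi$ be as in proposition \ref{model}. There is a PL map $f\colon X\to\R^d$ of polynomial size such that $\tilde f\colon P(X)\to\R^d$ is nowhere zero and is equivariantly homotopic to $\Psi$ in $\R^d\smallsetminus0$.
\end{proposition}

{\em Proof.} We replace the coordinates of $\Psi$ one at a time. Suppose that $\Psi_j=\tilde f_j$ for $j<i$, where the $f_j$ are PL functions on $X$.

Add to $\Psi$ the map $\tilde h$, where $h\colon X\to\R^d$ is small, generic, and linear on the original simplices of $X$. This changes neither the homotopy class nor the form of the first $i-1$ coordinates, and the size remains polynomial. Consider
$$\Sigma=\{(x,y)\in P(X):\ \Psi_j(x,y)=0\text{ for all } j\neq i\}.$$
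If $(x,y)$ and $(x,y')$ are distinct points of $P(X)$, then $x-y$ and $x-y'$ are linearly independent as vectors of barycentric coordinates, since the support of $x$ is disjoint from those of $y$ and $y'$. So the condition that both pairs lie in $\Sigma$ has codimension $2m$ in the space of maps $h$. There are only $3n<2m$ parameters $(x,y,y')$. Therefore $\pi$ is injective on $\Sigma$.

The function $\Psi_i$ has no zeros on $\Sigma$. Its sign divides $\Sigma$ into two compact polyhedra $\Sigma^+,\Sigma^-$, which are exchanged by the involution and have disjoint projections. Triangulate $X$ so that $\pi(\Sigma^+)$ and $\pi(\Sigma^-)$ are subcomplexes. Let $f_i$ be linear on simplices, equal to $\pm1$ at the vertices of $\pi(\Sigma^\pm)$ and to $0$ at all others. Then $\tilde f_i=\pm2$ on $\Sigma^\pm$. So the linear homotopy replacing $\Psi_i$ with $\tilde f_i$ creates no zeros. Each of the $d$ steps increases the size polynomially. \qed

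\smallskip

The next lemma, a cylindrical decomposition argument valid for all $d$, converts a bound on size into a bound on distances.

\begin{lemma}\label{straight} \sl
Given $M\geq2$ simplices in $[0,1]^d$, there is a triangulation $\mathcal T$ of the cube in which all of them are subcomplexes, and an orientation-preserving homeomorphism onto a box in $[0,M^C]^d$ which is linear on the simplices of $\mathcal T$ and takes its vertices to integer points. Here $C=C(d)$, and $\mathcal T$ has at most $M^C$ simplices. Moreover, disjoint simplices with integer vertices in $[0,R]^d$, $R\geq2$, are at least $R^{-C}$ apart.
\end{lemma}

{\em Proof.} Use induction on $d$, the case $d=0$ being trivial. For each face of a given simplex which projects injectively to $[0,1]^{d-1}$, choose an affine function whose graph contains that face. Include also the constants $0$ and $1$. By induction, the base $[0,1]^{d-1}$ has a triangulation of the required kind in which the projections of all faces, and the loci where two of the functions agree, are subcomplexes. Truncate the functions to take values in $[0,1]$. Over each closed simplex of the base they are linear and totally ordered. Their graphs and the bands between consecutive graphs form a convex cell complex, in which the given simplices are subcomplexes. Let $\mathcal T$ be its barycentric subdivision.

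Now move the base to its integer position. At each vertex of the base, replace the values of the functions by their ranks, with equal values getting equal ranks and with the bottom and top values independent of the vertex. Extend linearly over simplices. This preserves all equalities and inequalities between the functions. The result is an isomorphic convex cell complex with integer vertices, and the isomorphism induces a homeomorphism which is linear on $\mathcal T$. Each cell has at most $2d$ vertices, so multiplying by $(2d)!$ makes all barycenters integral. All bounds grow polynomially.

For the last statement, apply Cramer's rule to the linear inequalities satisfied by an affine function which is at least $1$ on one simplex and at most $-1$ on the other. \qed

\begin{proposition}\label{containers} \sl
For every equivariant map $\Phi\colon P(K)\to S^m$ there are $k$-connected open sets $U_\sigma$ in the ball of radius $1/2$, indexed by the simplices of $K$, such that

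{\rm (i)} $U_\sigma\cap U_\tau=U_{\sigma\cap\tau}$ if $\sigma\cap\tau\neq\emptyset$;

{\rm (ii)} ${\rm dist}(U_\sigma,U_\tau)\geq N^{-C}$ if $\sigma\cap\tau=\emptyset$;

{\rm (iii)} some map $g\colon K\to\R^d$ with $g(\sigma)\subset U_\sigma$ for all $\sigma$ has Gauss map equivariantly homotopic to $\Phi$.
\end{proposition}

{\em Proof.} Take $X$ and $f$ from propositions \ref{model} and \ref{removal}, and make $f$ generic by a small perturbation. Since $3n<2d$, no point has three preimages. For $x\in X$ let $c(x)$ be the smallest $\sigma$ with $x\in X_\sigma$. For $p\in Y=f(X)$ let $c(p)$ be the intersection of the simplices $c(x)$ over the one or two preimages $x$ of $p$. It is nonempty because $\tilde f\neq0$ on $P(X)$. Set
$$Y_\sigma=\{p\in Y:\ c(p)\subset\sigma\}=\bigcup_{\alpha\cap\beta\subset\sigma}f(X_\alpha)\cap f(X_\beta).$$
These are subcomplexes of a triangulation of $Y$ of polynomial size. They satisfy $f(X_\sigma)\subset Y_\sigma$ and $Y_\sigma\cap Y_\tau=Y_{\sigma\cap\tau}$, where $Y_\emptyset=\emptyset$.

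Next go through the simplices $\sigma$ in order of increasing dimension. For each of them, take the cone on the $k$-skeleton of the current $Y_\sigma$ from a generic point, and add it to $Y$ and to all $Y_\tau$ with $\tau\supset\sigma$. The cones have dimension at most $k+1<n$. Since $k+n+1<d$, the cone point avoids the affine span of any $k$-simplex together with any simplex of the current $Y$. So the cone is embedded and meets the current $Y$ only in its base. The intersection property is preserved, and each $Y_\sigma$ becomes $k$-connected. The simplices of any one dimension multiply the size by at most $N+2$, so it remains polynomial.

Place $Y$ in the interior of a cube and apply lemma \ref{straight}. Let $U_\sigma$ be the open star of the image of $Y_\sigma$ in the second barycentric subdivision of the integer triangulation. It deformation retracts to that image, and (i) holds. For disjoint $\sigma,\tau$ the closures of $U_\sigma,U_\tau$ are disjoint subcomplexes, whose vertices have bounded denominators. After rescaling into the ball, (ii) follows from the last statement of the lemma. Finally, let $g$ be $f\iota$ followed by the homeomorphism and the rescaling. An orientation-preserving PL embedding of a cube is isotopic to the inclusion, so (iii) holds. \qed

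\section{From almost embeddings to embeddings.}\label{sec:embed}

It remains to remove the intersections of adjacent simplices, and the self-intersections, without losing thickness. No estimates on size are needed here.

\begin{proposition}\label{embed} \sl
Let $U_\sigma\subset\R^d$ be $k$-connected open sets such that $U_\sigma\cap U_\tau=U_{\sigma\cap\tau}$ if $\sigma\cap\tau\neq\emptyset$, and ${\rm dist}(U_\sigma,U_\tau)\geq T>0$ otherwise. Suppose $g(\sigma)\subset U_\sigma$ for all $\sigma$. Then there is a PL embedding which takes each $\sigma$ into the $T/4$-neighborhood of $U_\sigma$, and whose Gauss map is equivariantly homotopic to that of $g$.
\end{proposition}

Let $D\subset K\times K$ be the diagonal. We use the following controlled form of Weber's theorem, due to Repov\v{s} and Skopenkov \cite{RS} for PL maps and to Melikhov \cite[1.7(a)]{Mel} for continuous ones.

\begin{theorem}\label{approx} \sl
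Let $2d\geq3n+3$, and let $g\colon K\to\R^d$ be a continuous map of an $n$-complex. If $\tilde g$ is a uniform limit of equivariant maps $K\times K\to\R^d$ which vanish only on $D$, then $g$ is a uniform limit of PL embeddings.
\end{theorem}

For any triangulation of $K$, the space $K\times K\smallsetminus D$ has an equivariant semialgebraic deformation retraction onto the union of the products of disjoint simplices. In barycentric coordinates it sends $(x,y)$ to the normalized positive and negative parts of $x-y$. Use it to extend the Gauss map of the given $g$ to an equivariant map $\Phi\colon K\times K\smallsetminus D\to S^m$, which is fixed from now on.

A {\em defect set} of a map $g\colon K\to\R^d$ is a closed symmetric set $B\supset D$ in $K\times K$, off which $\tilde g\neq0$ and $\tilde g/|\tilde g|$ is equivariantly homotopic to $\Phi$. A closed symmetric neighborhood of $B$ is then a defect set of every map sufficiently close to $g$. We call $|\tilde g(x,y)|$ the {\em length} of the pair $(x,y)$. The plan is to shrink all pairs in a defect set. The first lemma puts this set in general position.

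\begin{lemma}\label{generic} \sl
Let $g$ be a generic PL map, $O$ an open symmetric set containing a defect set of $g$, and $\eta>0$. Let $E\subset K$ and $F\subset K\times K\smallsetminus D$ be semialgebraic, with $\dim E\leq k$ and $\dim F\leq k+1$. Then $g$ has a semialgebraic defect set $B\subset O$ with $\dim(B\smallsetminus D)\leq k$, whose part $B^+$ of length greater than $\eta$ has the following properties:

{\rm (i)} $\pi$ is injective on $B^+$;

{\rm (ii)} $\pi(B^+)$ is disjoint from $E$ and from the closure of $\pi(B\smallsetminus(B^+\cup D))$;

{\rm (iii)} $\pi(B^+)\times\pi(B^+)$ is disjoint from $F$.
\end{lemma}

{\em Proof.} Triangulate $K$ so finely that every product cell meeting the given defect set lies in $O$. On the union of the remaining cells $\tilde g/|\tilde g|\simeq\Phi$. Extend this map over all products of disjoint simplices, approximate it by an equivariant PL map, and compose with the retraction above. We get an equivariant semialgebraic map $\Psi$ on $K\times K\smallsetminus D$, homotopic to $\Phi$ in $\R^d\smallsetminus 0$, with $|\Psi|>1/2$ everywhere and $\langle\Psi,\tilde g\rangle>0$ outside $O$. Put
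$$B=D\cup\{(x,y)\notin D:\ \tilde g(x,y)\in(-\infty,0]\cdot\Psi(x,y)\}.$$
Then $B\subset O$, and the linear homotopy from $\tilde g$ to $\Psi$ shows that $B$ is a defect set. This remains true after a small perturbation of $\Psi$.

Realize $K$ in a Euclidean space. Equivariant polynomial maps $H(x,y)\in\R^d$ of degree at most $3$ take arbitrary values at any two distinct unordered pairs off the diagonal. Replace $\Psi$ by $\Psi+H$, with $H$ small and generic. For a pair of positive length, membership in $B$ has codimension $m$. The pairs of length zero off $D$ have dimension at most $2n-d$. Hence $\dim(B\smallsetminus D)\leq2n-m=k$.

Now add $\max(0,|\tilde g|-\eta)\,H'$, with $H'$ small and generic. This does not affect $B\smallsetminus B^+$, so we may first enlarge $E$ to include the closure of $\pi(B\smallsetminus(B^+\cup D))$. As before, $\dim B^+\leq k$. Property (i) holds because $3n<2m$, and (ii) holds because $k+n<m$. For (iii), suppose $(x,x')\in F$ and $(x,y),(x',y')\in B^+$. If the two unordered pairs are distinct, this is excluded by $k+1+2n<2m$. If they coincide, it is excluded by $k+1<m$. \qed

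\begin{lemma}\label{shrink} \sl
Let $B$ be a defect set of $g$, let $\eta,\zeta>0$, and let $\gamma\colon B\times[0,1]\to\R^d$ be a family of paths with
$$\gamma(x,y,0)=g(x),\qquad\gamma(x,y,1)=\gamma(y,x,1).$$
Suppose $\gamma(x,y,t)=g(x)-\frac t2\,\tilde g(x,y)$ for all pairs of length at most $4\eta$. Then there is a map $g'$ with a defect set on which $|\tilde g'|\leq4\eta$, such that every point $g'(w)$ is within $\zeta$ of some $\gamma(x,y,t)$ with $|x-w|<\zeta$.
\end{lemma}

{\em Proof.} In this proof ``close'' refers to errors which may be taken as small as we please. Extend $\gamma$ over a small symmetric neighborhood $O$ of $B$, where its properties hold up to such errors. Replace $g$ by a close generic PL map. By lemma \ref{generic} it has a defect set $B_1\subset O$ such that $\pi$ is injective on the compact set of pairs in $B_1$ of length at least $\eta/2$.

By Tietze's theorem there is a homotopy $\Gamma\colon K\times[0,1]\to\R^d$ starting at $g$, with $\Gamma(x,\cdot)$ close to $\gamma(x,y,\cdot)$ for all these pairs. The same is then true for all pairs of length at least $3\eta/4$ in some symmetric neighborhood $O_1\subset O$ of $B_1$. Replace $\Gamma$ by a generic PL map, so close that the new $g=\Gamma(\cdot,0)$ has a defect set in $O_1$. Consider
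\begin{align*}
E_0&=\{x:\ \Gamma(x,s)=\Gamma(x',0)\text{ for some } s \text{ and some } x'\neq x\},\\
F_0&=\{(x,x')\notin D:\ \Gamma(x,s)=\Gamma(x',s')\text{ for some } s,s'\}.
\end{align*}
By genericity, $\dim E_0\leq2n+1-d=k$ and $\dim F_0\leq k+1$. The set $\overline{F_0}\cap D$ lies in the frontier of $F_0$, so its dimension is at most $k$. Apply lemma \ref{generic} in $O_1$, with
$$E=\overline{E_0}\cup\pi(\overline{F_0}\cap D),\qquad F=\overline{F_0}\smallsetminus D,$$
to obtain a defect set $B_2$. Let $J$ be the projection of the pairs in $B_2$ of length at least $2\eta$. It is compact, it misses $\overline{E_0}$, and $J\times J$ misses $\overline{F_0}$. Choose a small neighborhood $V$ of $J$ with the same two disjointness properties.

Let $\lambda\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,2\eta]$ and to $1$ on $[3\eta,\infty)$. By (i) and (ii) of lemma \ref{generic}, the formula
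$$\theta(x)=\lambda(|\tilde g(x,y)|),\qquad(x,y)\in B_2\smallsetminus D,$$
defines a function which extends continuously to the closure of $\pi(B_2\smallsetminus D)$ and vanishes off $J$. Extend it to $\theta\colon K\to[0,1]$ supported in $V$, and set
$$g_t(w)=\Gamma(w,t\,\theta(w)),\qquad g'=g_1 .$$
If $w\in V$ and $w'\neq w$, then $g_t(w)\neq g_t(w')$. Indeed, equality would give $w\in E_0$ when $w'\notin V$, and $(w,w')\in F_0$ when $w'\in V$. Thus the zero set of $\tilde g_t$ is independent of $t$, and $B_2$ is a defect set of $g'$.

Consider a pair in $B_2\smallsetminus D$. If its length is at most $2\eta$, its points do not move. If the length is between $2\eta$ and $3\eta$, they move for equal times along paths close to the two halves of the segment joining them. If it is at least $3\eta$, they end up close to each other. In all cases $|\tilde g'|\leq4\eta$. The last assertion holds for $w\in V$ because $V$ is small, and for the other points by taking $(x,y)=(w,w)$. \qed

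\smallskip

{\em Proof of proposition \ref{embed}.} We may assume that $g$ is a generic PL map. It has a defect set disjoint from $P(K)$. By lemma \ref{generic} it has such a set $B$ which is semialgebraic, with $\dim(B\smallsetminus D)\leq k$. Let $c(x)$ be the smallest simplex containing $x$, so that $c(x)\cap c(y)\neq\emptyset$ on $B$.

We construct paths as in lemma \ref{shrink}, with $\gamma(x,y,t)\in U_{c(x)}$. Choose $\eta_0$ smaller than the distance from $g(\sigma)$ to the complement of $U_\sigma$, for all $\sigma$. For pairs of length at most $\eta_0$ use the half-segments. They lie in $U_{c(x)}\cap U_{c(y)}=U_{c(x)\cap c(y)}$. Triangulate the set of pairs in $B$ of length at least $\eta_0$ equivariantly, so that those of length $\eta_0$ form a subcomplex and $c(x),c(y)$ are constant on each open simplex. These simplices have dimension at most $k$, and the sets $U_\sigma$ are $k$-connected and increase with $\sigma$. So by induction over the skeleta we can first extend the common endpoint $\gamma(x,y,1)=\gamma(y,x,1)\in U_{c(x)\cap c(y)}$, and then the paths in $U_{c(x)}$.

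Put $\epsilon=T/100$. Apply lemma \ref{shrink} with $4\eta\leq\min(\eta_0,\epsilon)$ and with $\zeta$ small. By compactness, the resulting map $g_1$ takes each $\sigma$ into the $\epsilon$-neighborhood of $U_\sigma$. It has a defect set on which $|\tilde g_1|\leq\epsilon$. This set misses $P(K)$, so the Gauss map of $g_1$ is homotopic to $\Phi$.

Now apply the lemma repeatedly, using half-segments for all pairs. We obtain maps $g_i$ having defect sets with lengths at most $\epsilon_i=2^{1-i}\epsilon$, and with $|g_{i+1}-g_i|\leq\epsilon_i$. They converge to a map $g_\infty$ within $2\epsilon$ of $g_1$. Cutting off the homotopy in the definition of a defect set gives an equivariant map $\Phi_i\colon K\times K\smallsetminus D\to S^m$, equal to $\tilde g_i/|\tilde g_i|$ wherever $|\tilde g_i|\geq2\epsilon_i$. The maps
$$\big(|\tilde g_i(x,y)|+\epsilon_i|x-y|\big)\,\Phi_i(x,y),$$
extended by zero, vanish only on $D$ and converge uniformly to $\tilde g_\infty$. By theorem \ref{approx} there is a PL embedding within $\epsilon$ of $g_\infty$. It is within $3\epsilon$ of $g_1$, so it has the required properties. \qed

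\smallskip

{\em Proof of theorem \ref{realize}.} Apply proposition \ref{embed}, with $T=N^{-C}$, to the sets and the map given by proposition \ref{containers}. The resulting embedding lies in $B^d$, its thickness is at least $T/2$, and its Gauss map is equivariantly homotopic to $\Phi$. Increasing $C$ by one completes the proof of theorem \ref{realize}, and with it the proof of theorem \ref{main}. \qed

\smallskip

Table 1 compares these results with the known bounds for the two measures studied in \cite{FK}.

\begin{table}[h]
\small
\begin{tabular}{c|ccc}
range & PL size & thickness of \cite{FK} & $\thk_d$\\ \hline
$d\geq2n+1$ & P & P & P\\
$(3n+3)/2\leq d\leq2n$ & E & E & {\bf P}\\
$5\leq d\in\{n,n+1\}$ & N & {\bf N} & {\bf N}
\end{tabular}
\medskip
\caption{Worst-case complexity of embeddable $n$-complexes in $\R^d$: P = polynomial, E = at least exponential, N = non-recursive. The bold entries are proved here; for the others see \cite{GG, MTW, FK}.}
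\end{table}

{\bf Remark.} In all dimensions, lemma \ref{straight} shows that a complex with a PL embedding of size $M$ has $\thk_d\geq M^{-C}$. For $\thk_d$ this is a polynomial estimate of the kind suggested in \cite[Section 3, Remark 3]{FK}. Theorem \ref{main} shows that it can be far from sharp.

\smallskip

We have not tried to optimize the exponent in theorem \ref{main}, and the proof does not reach the value $1/(d-n)$ of the stable range. Our results also leave aside the codimensions between the last two rows of the table.

\smallskip

{\bf Question.} What is the optimal exponent for $n$-complexes of bounded local complexity in $\R^{2n}$, $n\geq3$?

\smallskip

{\bf Question.} Does $\thk_d$ have a polynomial, or at least a recursive, lower bound for embeddable $n$-complexes when $n+3\leq d<(3n+3)/2$?

\end{document}
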